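# Microsheaves on arbitrary Liouville domains: invariance without isotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shende attached a microlocal category to a Liouville domain with stratifiable isotropic skeleton. Its invariance was later proved under isotropy hypotheses on the skeleton and the stops. We remove these hypotheses. For every Liouville domain with a Maslov datum, and every closed stop, the category of conic microsheaves is presentable, dualizable and invariant under Liouville homotopy. For the empty stop it depends only on the completed symplectic manifold and its Maslov datum.

## 1. Introduction

Fix a compactly generated stable symmetric monoidal coefficient category $\mathcal C$, such as modules over a commutative ring, or spectra. Let $(W,\lambda)$ be a Liouville domain with Liouville field $Z$ and completion $\widehat W$. We allow corners, with $Z$ pointing out of every face. Fix a Maslov datum in the sense of [NS], for example a stable polarization as in [Sh].

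Let $\mathcal S_\lambda$ be the sheaf of categories on $\widehat W$ formed by the microsheaves on $(\widehat W\times\mathbb R,\,dz+\lambda)$ that are supported in $\{z=0\}$. Their supports are unions of Liouville trajectories [NS]. Sections over a compact set always mean germs along that set. Following [NS], put
$$\mathfrak S(W,\lambda)=\mathcal S_\lambda(W).$$

For closed $\Lambda\subset W$, let $\mathfrak S_\Lambda(W,\lambda)$ be the full subcategory of objects whose support meets $W$ within $\Lambda$. For a closed *stop* $\mathfrak f\subset\partial W$, let $\mathfrak S(W,\lambda;\mathfrak f)$ consist of the objects whose support meets $\partial W$ within $\mathfrak f$. This is $\mathfrak S_\Lambda$ for $\Lambda$ the union of the skeleton and the trajectories ending in $\mathfrak f$. In particular, $\mathfrak S(W,\lambda;\emptyset)$ is the category $Sh(W)$ of [Sh].

### Previous results

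Shende [Sh] showed that the sheaf of categories on a Whitney stratifiable isotropic skeleton depends only on the stable polarization. He expected its global sections to be invariant under Liouville deformation.

Nadler and Shende extended the construction to Maslov data. They proved invariance, and quantized compact exact Lagrangians, for "sufficiently Weinstein" domains, that is, under an isotropy condition on the skeleton [NS, Thm. 1.3]. Their version with stops imposes the same condition on the relative skeleton. W. Li showed that the condition is needed only at the two ends of a homotopy (see the footnote to that theorem).

Under isotropy hypotheses, the categories are identified with module categories of wrapped Fukaya categories in the stably polarized case [GPS], and have duality and functoriality properties [LNS]. Hu and Shende [HS] proved that the wrapped Fukaya category of a weakly Weinstein manifold is invariant under arbitrary symplectomorphisms.

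### New results

**Theorem A.** *Let $(W,\lambda)$ be any Liouville domain with a Maslov datum.*

1. *For every closed $\Lambda\subset W$, the category $\mathfrak S_\Lambda(W,\lambda)$ is presentable and dualizable, and is closed under limits and colimits in $\mathfrak S(W,\lambda)$. Restriction to a Liouville subdomain $W'\subset\operatorname{int}W$ containing the skeleton is an equivalence $\mathfrak S(W,\lambda)\simeq\mathfrak S(W',\lambda)$.*

2. *For every $f\in C_c^\infty(\operatorname{int}W)$ there is an equivalence
$$\Phi:\mathfrak S(W,\lambda+df)\xrightarrow{\ \sim\ }\mathfrak S(W,\lambda).$$
It commutes with restriction to $\partial W$, and fixes every object whose support misses $\operatorname{supp}f$. Consequently, for every closed stop $\mathfrak f$, the category $\mathfrak S(W,\lambda;\mathfrak f)$ is invariant under Liouville homotopy, with $\mathfrak f$ carried along by the Gray isotopy.*

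3. *Every exact codimension-zero embedding of a Liouville domain $(W',\lambda')$ in $\operatorname{int}W$ induces a fully faithful functor $\mathfrak S(W',\lambda';\emptyset)\to\mathfrak S(W,\lambda;\emptyset)$ with both adjoints. Here $W'$ carries the restricted Maslov datum.*

4. *Up to equivalence, $\mathfrak S(W,\lambda;\emptyset)$ depends only on the symplectic manifold $(\widehat W,d\lambda)$ and its Maslov datum.*

This goes beyond the earlier results in two directions.

* **The domain is arbitrary.** The theorem covers, for example, the domains with disconnected boundary of [Mc, MNW]. These have homology above the middle dimension, so no Liouville form on them has a stratified isotropic skeleton.
* **The support is arbitrary.** Even when $W$ is Weinstein, the earlier invariance theorems do not cover general closed stops or the whole category $\mathfrak S(W,\lambda)$.

"Dualizable" cannot be strengthened to "compactly generated". Indeed $\mathfrak S(D^*N)$ is the category of all sheaves on $N$, whose compact objects are locally constant [Ha].

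The main tool is the following theorem, whose notation is defined in §2.

**Theorem B.** *Let $M$ be a closed manifold, $R_a$ a Reeb flow on $S^*M$, and $\Lambda\subset S^*M$ a closed set. Suppose $R_{a_n}\Lambda\cap\Lambda=\emptyset$ for some sequence $a_n\downarrow0$. Then for every compact $K\subset\Lambda$, the sheafification functor $\mathcal P_\Lambda(K)\to\mu sh_\Lambda(K)$ is an equivalence.*

Thus every microsheaf on such a $\Lambda$ is represented by a single sheaf, with no regularity assumption on $\Lambda$.

We do not compare $\mathfrak S$ with a Fukaya category in the non-Weinstein case, and we do not study higher coherences among the equivalences $\Phi$.

**Sources of ideas.** Theorem B is an asymptotic form of Guillermou's doubling [Gu], developed further in [NS, KL]. Locality at small energy goes back to Tamarkin [Ta2], and the quotient by torsion objects to [Ta1, GS]. Lemma 2.1 and the limit taken in §4 follow [AI1, AI2, GV]. Contracting by the lifted Liouville flow comes from [NS]. Part (4) uses nested domains as in [HS].

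## 2. Tools

### 2.1. Sheaves of categories and microsheaves

Categories are $\infty$-categories, and sheaves of categories take values in $\mathrm{Cat}_\infty$ of a larger universe. Stable idempotent-complete categories are closed under limits and filtered colimits. We use three general facts.

**(K)** A sheaf on a locally compact Hausdorff space is the same as a functor $\mathcal F$ on compact sets such that $\mathcal F(\emptyset)$ is trivial, $\mathcal F(K_1\cup K_2)=\mathcal F(K_1)\times_{\mathcal F(K_1\cap K_2)}\mathcal F(K_2)$, and $\mathcal F(K)$ is the colimit over the compact neighbourhoods of $K$ [HTT, 7.3.4.9].

**(H)** If $Q$ is a compact manifold, the sections over $K\times Q$ of the pullback of $\mathcal F$ are $\operatorname{Fun}(Q,\mathcal F(K))$, with $Q$ viewed as an $\infty$-groupoid [HA, §A.2].

**(D)** A presentable stable category is dualizable if and only if products distribute over filtered colimits [Ef, §1]. Hence it is dualizable if it has a conservative functor to a dualizable category that preserves limits and colimits.

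From the construction of $\mu sh$ on contact manifolds ([Sh], [NS]; see also [CKNS, §4]) we use the following. All the identifications respect supports.

**(M1)** The sheaf $\mu sh$ is compatible with open contact embeddings, and homotopic Maslov data give equivalent sheaves. On a cosphere bundle with its fibre polarization, it is the Kashiwara–Schapira stack.

**(M2)** Give $T^*Q$ its fibre polarization. The microsheaves on $V\times T^*Q$ supported on $V\times Q$ form the pullback of $\mu sh_V$.

**(M3)** Let $Y$ be exact symplectic, with Lagrangian Grassmannian bundle $P\to Y$. A neighbourhood $X$ of $P$ in its fibrewise cotangent bundle has a canonical stable polarization. Given a Maslov datum on $Y$, there is a map $\gamma:P\to B\mathrm{Pic}(\mathcal C)$ such that the $\gamma$-twisted microsheaves on $X\times\mathbb R$ supported on $P\times\mathbb R$ form the pullback of $\mu sh_{Y\times\mathbb R}$.

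Statement (M3) is the descent by which $\mu sh$ is defined for general Maslov data. For stable polarizations, neither (M3) nor any twisting is needed below.

### 2.2. Sheaves on a closed manifold

Let $M$ be a closed manifold. Write $\mathrm{Sh}(M)$ for $\mathcal C$-valued sheaves, possibly twisted by a map $M\to B\mathrm{Pic}(\mathcal C)$. Write $SS(F)\subset T^*M$ for the microsupport and $ss(F)\subset S^*M$ for its projectivization. For closed $A\subset S^*M$, let $\mathrm{Sh}_A$ consist of the $F$ with $ss(F)\subset A$.

For open $U\subset S^*M$ put $\mathcal P(U)=\mathrm{Sh}(M)/\mathrm{Sh}_{U^c}$. For compact $K$ this gives
$$\mathcal P(K)=\mathrm{Sh}(M)/\{F: ss(F)\cap K=\emptyset\}.$$
The Kashiwara–Schapira stack is the sheafification $m:\mathcal P\to\mu sh$. The full subpresheaves $\mathcal P_\Lambda$ and $\mu sh_\Lambda$ consist of the objects whose microsupport lies in $\Lambda$ over the open set in question.

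Contact Hamiltonians are functions on $T^*M$ that are homogeneous of degree one. Once a contact form is chosen, we also view them as functions on $S^*M$.

The following facts are standard. For unbounded sheaves and general coefficients see [RS, NS, Ku].

**(S1)** The microsupport estimates hold for proper direct images [KS, 5.4.4], for noncharacteristic $\otimes$ and $\mathcal Hom$ [KS, 5.4.14], and for general $\mathcal Hom$ [KS, 6.4.5 and 6.2.8]. Each $\mathrm{Sh}_A$ is presentable and closed under limits and colimits [GV, Ku].

**(S2)** [GKS, §3] Let $(\varphi_u)_{u\in\mathbb R^d}$ be a family of contactomorphisms with $\varphi_0=\mathrm{id}$ and Hamiltonian $H_u$, and let $\sigma$ be the coordinate dual to $u$. Every $F$ extends, uniquely and functorially, to a sheaf $\mathcal F$ on $M\times\mathbb R^d$ with $SS(\mathcal F)\subset\{\sigma=-H_u\}$. Denote its slices by $F_u=\varphi_uF$. The functors $\varphi_u$ are equivalences and $ss(F_u)=\varphi_u(ss F)$. The nonzero covectors of $SS(\mathcal F)$ project to $ss(F_u)$.

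**(S3)** Let $p:M\times\mathbb R\to M$ be the projection. If $SS(\mathcal E)\subset\{\sigma\le0\}$, then $p_*(\mathcal E_{[a,b]})\to\mathcal E_a$ is invertible [KS, 5.2.3].

Call a path $(F_t)_{t\in[0,1]}$ as in (S2) *nonnegative* if $H_t\ge0$ on $ss(F_t)$. By (S3), the left arrow of
$$F_0\leftarrow p_*(\mathcal F_{[0,1]})\to F_1\tag{2.1}$$
is then invertible. This defines the *continuation map* $F_0\to F_1$, whose fibre is $p_*(\mathcal F_{[0,1)})$. Continuation maps are natural, commute with the functors of (S2), and compose under concatenation. They are unchanged by homotopies of nonnegative paths with fixed ends: such a homotopy gives a map between two sheaves pulled back along $p$, and $p^*$ is fully faithful. See [Ku, §3].

Statements (S1) and (S3) are local on $M$, so they hold for twisted sheaves. So does (S2). For short times the kernel of [GKS] and its inverse are supported near the diagonal, where the two pullbacks of the twist are identified. Longer times follow by composition.

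### 2.3. Three lemmas

Let $T_a$ be the flow of a time-independent Hamiltonian $\rho\ge0$, with continuation maps $\tau_a:F\to T_aF$ for $a\ge 0$. Call $F$ *$a$-torsion* if $\tau_a(F)=0$, and *torsion* if this holds for some $a$.

**Lemma 2.1.**

1. *An extension of an $a$-torsion object by a $b$-torsion object is $(a+b)$-torsion. A sequential colimit of $a$-torsion objects is $2a$-torsion.*
2. *If $0\le H_t\le c\rho$ on $ss(F_t)$ for $t\in[0,1]$, then the cone of $F_0\to F_1$ is $2c$-torsion.*
3. *If $c\ge0$ and $H_t\ge c\rho$ on $ss(F_t)$ for $t\in[0,1]$, then $F_0\to F_1$ factors through $\tau_c(F_0)$.*

*Proof.* (1) Let $A\to B\to C$ be a triangle with $\tau_a(A)=0$ and $\tau_b(C)=0$. Then $\tau_b(B)$ factors through $T_bA$, so $\tau_{a+b}(B)=0$. Direct sums of $a$-torsion objects are $a$-torsion, and a sequential colimit is the cone of a map between two direct sums.

For (2) and (3), consider the two-parameter family $T_aF_t$. Since $T$ preserves the homogeneous function $\rho$, a direction $(\dot t,\dot a)$ is nonnegative when $\dot tH_t+\dot a\rho\ge0$ on $ss(F_t)$.

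In (3), the directions $(0,1)$ and $(1,-c)$ are nonnegative. Homotope the given path linearly to the broken path $(0,0)\to(0,c)\to(1,0)$.

In (2), the directions $(1,0)$ and $(-1,c)$ are nonnegative. They give maps
$$F_0\xrightarrow{u}F_1\xrightarrow{v}T_cF_0\xrightarrow{T_cu}T_cF_1$$
whose two-step composites are $\tau_c$. Let $C$ be the cone of $u$. Since $vu=\tau_c$, the map $\tau_c(C)$ factors through $T_cF_1\to T_cC$. Since $(T_cu)v=\tau_c$, the composite $F_1\to C\to T_cC$ vanishes. Hence $\tau_{2c}(C)=0$. ∎

**Lemma 2.2.** *Let $U\subset S^*M$ be open. If $H_t=0$ on $ss(F_t)\cap U$ for all $t\in[0,1]$, then both arrows of (2.1) are invertible in $\mathcal P(U)$.*

*Proof.* By time reversal, it suffices to show that $p_*(\mathcal F_{[0,1)})$ has no microsupport in a given open $U'\Subset U$. Let $R$ be a Reeb flow and let $\mathcal G$ be the family $R_{et}F_t$ on $M\times\mathbb R_t\times\mathbb R_e$. Let $\mathcal E$ be the direct image of $\mathcal G_{\{0\le t<1\}}$ on $M\times\mathbb R_e$. Then $\mathcal E_0=p_*(\mathcal F_{[0,1)})$.

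For small $e<0$, the Hamiltonian in the $t$-direction is strictly negative on $ss(R_{et}F_t)\cap U'$. So the $t$-covector is strictly positive there. Since $SS(1_{[0,1)})\subset\{\sigma\ge0\}$, the tensor and direct image estimates give $ss(\mathcal E_e)\cap U'=\emptyset$.

The Hamiltonian in the $e$-direction is nonnegative for $t\in[0,1]$, so (S3) applies to $\mathcal E$. Therefore
$$\mathcal E_0=\operatorname{colim}_{e\uparrow0}\,p_*(\mathcal E_{[e,0]})\simeq\operatorname{colim}_{e\uparrow0}\,\mathcal E_e .$$
By (S1), this has no microsupport in $U'$. ∎

**Lemma 2.3.** *For closed $A'\subset A\subset S^*M$, the category $\mathrm{Sh}_A/\mathrm{Sh}_{A'}$ is presentable and dualizable. It is closed under limits and colimits in $\mathrm{Sh}(M)/\mathrm{Sh}_{A'}$.*

*Proof.* Untwisted sheaves on a manifold form a dualizable category [Ef, §6]. The twisted case follows from (D), by restricting to a finite trivializing cover.

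By (S1), all the inclusions have both adjoints. Hence the quotient functors preserve limits and colimits and have fully faithful left adjoints. This gives the closure statement. It also exhibits $\mathrm{Sh}_A/\mathrm{Sh}_{A'}$ as a retract of $\mathrm{Sh}(M)$ through colimit-preserving functors, which gives dualizability. ∎

## 3. Proof of Theorem B

In this section torsion refers to the Reeb flow $R$, whose Hamiltonian is the function $1$.

Let $\mathcal T\subset\prod_{n\ge1}\mathrm{Sh}(M)$ consist of the sequences $A=(A_n)$ such that $A_n$ is $\epsilon_n$-torsion for some $\epsilon_n\to0$. It is a stable subcategory by Lemma 2.1(1). Put
$$S(A)=\bigcap_N\overline{\bigcup_{n\ge N}ss(A_n)}.$$
Since $S^*M$ is compact, each neighbourhood of $S(A)$ contains $ss(A_n)$ for large $n$. For compact $K$, let $\mathcal T(K)$ be the idempotent completion of $\mathcal T/\{A:S(A)\cap K=\emptyset\}$.

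**Proposition 3.1.** *The assignment $K\mapsto\mathcal T(K)$ is a sheaf on $S^*M$.*

*Proof.* Of the three conditions in (K), only the Mayer–Vietoris condition needs an argument. Let $K=K_1\cup K_2$ and $\mathcal D=\mathcal T/\{A: S(A)\cap K=\emptyset\}$. Let $\mathcal N_1,\mathcal N_2,\mathcal N_{12}\subset\mathcal D$ consist of the $A$ for which $S(A)$ misses $K_1$, $K_2$, $K_1\cap K_2$ respectively.

*A cutoff.* Let $A\in\mathcal T$, let $H:S^*M\to[0,1]$ be smooth, and put $\delta_n=2\epsilon_n$. Write $R^H$ for the flow of $H$. Consider the continuation maps
$$A\xrightarrow{u}A'=(R^H_{\delta_n}A_n)\xrightarrow{v}A''=(R^{1-H}_{\delta_n}R^H_{\delta_n}A_n).$$
By Lemma 2.1(1) and (2), $A'$ and $A''$ lie in $\mathcal T$. Since $\delta_n\to0$, we have $S(A')=S(A'')=S(A)$. By Lemma 2.2,
$$S(\operatorname{cone}u)\subset S(A)\cap\operatorname{supp}H,\qquad S(\operatorname{cone}v)\subset S(A)\cap\operatorname{supp}(1-H).\tag{3.1}$$
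The composite $v_nu_n$ is the continuation map along $R^{1-H}_{t\delta_n}R^H_{t\delta_n}$, $t\in[0,1]$. For large $n$ this path has Hamiltonian at least $\delta_n/2=\epsilon_n$. By Lemma 2.1(3), $v_nu_n$ then factors through $\tau_{\epsilon_n}(A_n)=0$. Thus
$$vu=0\quad\text{in }\mathcal D.\tag{3.2}$$

*(a) $\mathcal N_1$ and $\mathcal N_2$ are orthogonal in both directions.* Suppose $S(A)\cap S(B)\cap K=\emptyset$. We show that every map $A\to B$ in $\mathcal D$ vanishes. Replacing $A$ by the apex of a roof does not change $S(A)\cap K$, so we may assume the map comes from $\mathcal T$.

Choose $H=1$ near $S(A)\cap K$ and $H=0$ near $S(B)$. For large $n$ the family $R^H_tB_n$ is constant, so $B_n\to R^H_{\delta_n}B_n$ is invertible. By naturality, our map factors through $u$. By (3.1), $v$ is invertible in $\mathcal D$. So $u=0$ by (3.2).

*(b) $\mathcal N_{12}$ is the thick subcategory generated by $\mathcal N_1$ and $\mathcal N_2$.* For $A\in\mathcal N_{12}$, choose $H=0$ near $S(A)\cap K_1$ and $H=1$ near $S(A)\cap K_2$. By (3.1), $\operatorname{cone}u\in\mathcal N_1$ and $\operatorname{cone}v\in\mathcal N_2$. The object $\operatorname{cone}(vu)$ is an extension of these two, and it equals $A[1]\oplus A''$ by (3.2).

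The rest is formal. On $\operatorname{Ind}\mathcal D$, let $G_i\to\mathrm{id}\to L_i$ be the localization triangle for $\operatorname{Ind}\mathcal N_i$. By (a) and (b), $G_1G_2=G_2G_1=0$ and $G_{12}=G_1\oplus G_2$. Hence $L_1L_2=L_2L_1=L_{12}$ and $\mathrm{id}=L_1\times_{L_{12}}L_2$. It follows that
$$\operatorname{Ind}\mathcal D\simeq\operatorname{Ind}(\mathcal D/\mathcal N_1)\times_{\operatorname{Ind}(\mathcal D/\mathcal N_{12})}\operatorname{Ind}(\mathcal D/\mathcal N_2).$$
The inverse takes the fibre product of the local representatives. An object is compact exactly when its two components are compact. Passing to compact objects gives the claim. ∎

*Proof of Theorem B.* For a category $\mathcal E$, let $\mathcal E^\infty=\operatorname{colim}_N\prod_{n\ge N}\mathcal E$ be the category of germs of sequences, with diagonal $\Delta:\mathcal E\to\mathcal E^\infty$. This construction preserves finite limits. Put
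$$\mathcal M(K)=\operatorname{colim}_{K'}\,\mu sh(K')^\infty,$$
where $K'$ runs over the compact neighbourhoods of $K$. By (K), $\mathcal M$ is a sheaf, and its values are idempotent complete.

Define the doubling functor
$$w(F)=\big(\operatorname{fib}(F\to R_{a_n}F)\big)_n.$$
It takes values in $\mathcal T$ by Lemma 2.1(2), and $S(wF)\subset ss(F)$. We obtain maps of presheaves
$$\mathcal P\xrightarrow{w}\mathcal T\xrightarrow{e}\mathcal M,$$
where $e$ applies $m$ to each term. The maps $w(F)_n\to F$ give a natural transformation $ew\to\Delta m$.

Both $\mathcal T$ and $\operatorname{Fun}([1],\mathcal M)$ are sheaves. By the universal property of sheafification, these data extend to a map $\bar w:\mu sh\to\mathcal T$ and a transformation $e\bar w\to\Delta$.

Now fix a compact $K\subset\Lambda$. Compose $\bar w$ with the termwise functor $\mathcal T(K)\to\mathcal P(K)^\infty$, whose target is idempotent complete. This gives a functor and two transformations
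$$r:\mu sh(K)\to\mathcal P(K)^\infty,\qquad\nu_0:rm\to\Delta,\qquad\nu:m^\infty r\to\Delta,$$
with $m^\infty\nu_0=\nu m$.

Suppose a sheaf $F$ has $ss(F)\cap U\subset\Lambda$ for a neighbourhood $U$ of $K$. For large $n$, the set $R_{-a_n}K$ lies in $U\setminus\Lambda$, so $R_{a_n}F=0$ in $\mathcal P(K)$. Hence $\nu_0$ is invertible on $\mathcal P_\Lambda(K)$. An object of $\mu sh_\Lambda(K)$ is represented by such sheaves on the members of a finite compact cover of $K$. The same argument on each member shows that $\nu$ is invertible on $\mu sh_\Lambda(K)$.

Let $F\in\mu sh_\Lambda(K)$ and write $rF=(F_n)$. Then $mF_n\simeq F$ for large $n$, and such an $F_n$ lies in $\mathcal P_\Lambda(K)$. This proves essential surjectivity.

For $F,G\in\mathcal P_\Lambda(K)$, the functors $m$, $r$, $m^\infty$ and the isomorphism $\nu_0$ give maps on homotopy classes
$$[F,G]\to[mF,mG]\to[F,G]^\infty\to[mF,mG]^\infty.$$
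By naturality of $\nu_0$ and $\nu$, both two-step composites are the diagonal. The first of these facts shows that $m$ is injective on $[F,G]$. The second shows that each $g\in[mF,mG]$ equals $m(g_n)$ for large $n$, where $(g_n)$ is its image in $[F,G]^\infty$. Applying this to all shifts of $G$ proves full faithfulness. ∎

## 4. Domains that embed in a cosphere bundle

Let $(X,\lambda)$ be a Liouville domain, with a possibly twisted sheaf $\mu sh$ on $\widehat X\times\mathbb R$. Call $X$ *embeddable* if the following holds. Every compact subset of $\widehat X\times\mathbb R$ has a neighbourhood $O$ with an open, coorientation-preserving contact embedding in some $S^*M$, with $M$ closed, under which $\mu sh|_O$ is identified with a twisted Kashiwara–Schapira stack.

Put $\Gamma=\{z=0\}$. The contact Hamiltonian $z$ generates the flow $\ell_t(x,z)=(Z^tx,e^tz)$. Call an open set $\Omega\Subset O$ *starlike* if it contains $(\text{skeleton})\times0$ and $\ell_{-t}\Omega\subset\Omega$ for all $t\ge0$.

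**Proposition 4.1.** *If $\Omega\supset X\times0$ is starlike, then
$$\mathcal P_\Gamma(\Omega)=\mathrm{Sh}_{\Gamma\cup\Omega^c}/\mathrm{Sh}_{\Omega^c}\longrightarrow\mathfrak S(X,\lambda)$$
is an equivalence. Consequently Theorem A(1) holds for embeddable domains.*

*Proof.* Cut off the Hamiltonian $-z$ outside a neighbourhood of $\overline\Omega$. For $t\ge0$, (S2) gives an equivalence $\ell_{-t}:\mathcal P_\Gamma(\Omega)\to\mathcal P_\Gamma(\ell_{-t}\Omega)$. The Hamiltonian vanishes on $\Gamma$. So Lemma 2.2, with $U=\ell_{-t}\Omega$, identifies this equivalence with the restriction functor. This applies to every starlike set.

If $\Omega'\subset\Omega$ is also starlike, then $\Omega\supset\Omega'\supset\ell_{-t}\Omega\supset\ell_{-t}\Omega'$ for large $t$. By the two-out-of-six property, $\mathcal P_\Gamma(\Omega)\to\mathcal P_\Gamma(\Omega')$ is an equivalence.

The starlike sets $\operatorname{int}(Z^\epsilon X)\times(-\epsilon,\epsilon)$ are cofinal among neighbourhoods of $X\times0$. Hence $\mathcal P_\Gamma(\Omega)\simeq\mathcal P_\Gamma(X\times0)$. Now apply Theorem B with $K=X\times0$ and $\Lambda=Z^\epsilon X\times0$, using a contact form equal to $dz+\lambda$ near $\Lambda$. Its Reeb field there is $\partial_z$, which displaces $\Lambda$. This proves the equivalence.

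The same argument applies to any subdomain containing the skeleton, which gives the restriction statement in A(1). For closed $\Lambda\subset X$, let $\Lambda^+$ be the union of $\Lambda$ and the forward trajectories of $\Lambda\cap\partial X$. Then $\mathfrak S_\Lambda$ corresponds to $\mathrm{Sh}_{(\Lambda^+\times0)\cup\Omega^c}/\mathrm{Sh}_{\Omega^c}$, and Lemma 2.3 applies. ∎

**Proposition 4.2.** *If $X$ is embeddable and $f\in C_c^\infty(\operatorname{int}X)$, there is an equivalence $\mathfrak S(X,\lambda+df)\simeq\mathfrak S(X,\lambda)$ commuting with restriction to $\partial X$.*

*Proof.* Let $g$ stand for either $0$ or $f$, and let $Z_g$ be the Liouville field of $\lambda+dg$. The shear $z\mapsto z+g$ identifies the contactization of $\lambda+dg$ with that of $\lambda$. It carries $\Gamma$ to $\Gamma_g=\{z=g\}$. It carries the scaling flow to the flow $\ell^g_t$ of the Hamiltonian $z-g$, along which $\dot z=z-g+Z_gg$.

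Choose $X_1=Z^{-\epsilon}X$ containing $\operatorname{supp}f$ in its interior, and choose $b>\max(|f|,|f-Z_ff|)$. Put
$$B=X_1\times[-b,b],\qquad\Omega=\operatorname{int}(Z^1X)\times(-3b,3b).$$
Embed a neighbourhood of $\overline\Omega$ in $S^*M$. For both values of $g$, the flow $\ell^g_{-t}$ maps $B$ and $\Omega$ into themselves for $t\geq0$. Set $\mathcal A_g=\mathrm{Sh}_{\Gamma_g\cup\Omega^c}$. By Proposition 4.1,
$$\mathcal A_g/\mathrm{Sh}_{\Omega^c}\simeq\mathfrak S(X,\lambda+dg).\tag{4.1}$$

Choose $\rho=\rho_1(x)\rho_2(z)$ with both factors in $[0,1]$, such that $\rho=1$ near $B$, $\operatorname{supp}\rho\subset\operatorname{int}X\times(-2b,2b)$, and $Z\rho_1\le0$. Let $T_a$ be its flow. Let $\mathcal Q$ be the Verdier quotient of $\mathrm{Sh}(M)$ by the torsion objects for $T$. We show that $\mathcal A_0$ and $\mathcal A_f$ embed in $\mathcal Q$ with the same image.

**Step 1.** *For $F,G\in\mathcal A_g$ and $a\ge0$, the map $\operatorname{Hom}(F,G)\to\operatorname{Hom}(F,T_aG)$ is invertible.*

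Let $k=(z-g)\chi$, where $\chi\in C_c^\infty(\Omega)$ equals $1$ on $\operatorname{supp}\rho$. Then $k=0$ on $ss(F)$. We claim that
$$k\ge c\rho\quad\text{on }ss(T_aG)\cap\{\rho>0\},\tag{4.2}$$
with $c>0$ locally uniform in $a>0$.

A point of this set has the form $T_ay$ with $y\in\Gamma_g$. Along the flow, $\dot z=\rho-Z\rho\ge\rho$. While $|z|\le b$, the function $g$ is constant along the trajectory, because the vector field is $\partial_z$ on $B$ and $g$ is supported in $\operatorname{int}X_1$. Therefore
$$k(T_ay)\ge\min\Big(\int_0^a\rho(T_sy)\,ds,\ \ b-\max|g|\Big).$$
Since $\rho\le1$, and $|\dot\rho|\le\mathrm{const}\cdot\rho$ along the flow, (4.2) follows.

Let $\mathcal G$ be the family $(T_aG)$, let $q:M\times\mathbb R\to\mathbb R$ be the projection, and put $E=q_*\mathcal Hom(p^*F,\mathcal G)$. By [KS, 5.4.14], $\mathcal G_{[0,a)}\simeq\mathcal Hom(1_{M\times(0,a]},\mathcal G)$. Hence
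$$\operatorname{Hom}\big(F,\operatorname{fib}\tau_a(G)\big)=\operatorname{fib}\big(E((0,\infty))\to E((a,\infty))\big).$$
It suffices to show that $E$ is locally constant on $(0,\infty)$.

Suppose $(a,\sigma)\in SS(E)$ with $a>0$ and $\sigma\ne0$. View $\rho$ and $k$ as homogeneous functions. By the estimates in (S1), there are $a_n\to a$ and, in one chart, covectors $(x_n,\xi_n)\in SS(T_{a_n}G)$ and $(y_n,\eta_n)\in SS(F)$ such that $x_n,y_n$ have a common limit and
$$\xi_n-\eta_n\to0,\qquad|x_n-y_n|\,|\xi_n|\to0,\qquad\rho(x_n,\xi_n)\to-\sigma.$$
In particular $-\sigma>0$, and $|\xi_n|$ is eventually bounded below. Homogeneity gives
$$|k(x_n,\xi_n)-k(y_n,\eta_n)|\le\mathrm{const}\cdot\big(|x_n-y_n||\xi_n|+|\xi_n-\eta_n|\big)\to0.$$
But $k(y_n,\eta_n)=0$, while $\liminf k(x_n,\xi_n)\ge c|\sigma|$ by (4.2). This is a contradiction.

**Step 2.** *The functor $\mathcal A_g\to\mathcal Q$ is fully faithful.*

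By Lemma 2.1(2), each $\tau_a$ is invertible in $\mathcal Q$. If $G\to G'$ has $a$-torsion fibre, then $\tau_a(G)$ factors through it. So every morphism $F\to G$ in $\mathcal Q$ has the form $\tau_a^{-1}u$ with $u:F\to T_aG$. By Step 1 it comes from $\mathcal A_g$.

A morphism that vanishes in $\mathcal Q$ factors through a torsion object. It is therefore killed by some $\tau_a$, and vanishes by Step 1.

**Step 3.** *The two images agree.*

Let $\{g,g'\}=\{0,f\}$ and $F\in\mathcal A_{g'}$. Let $\varphi_t$ be the flow of $h=-(z-g)\rho$. It preserves $\Gamma_g$, fixes $\Omega^c$, and equals $\ell^g_{-t}$ on $B$ for $t\ge0$. Since $\Gamma_{g'}\subset\Gamma_g\cup B$,
$$ss(\varphi_tF)\subset\Gamma_g\cup\Omega^c\cup\ell^g_{-t}B.\tag{4.3}$$
On $\ell^g_{-t}B$ we have $|z-g|\le2be^{-t}$. Thus $|h|\le2be^{-t}\rho$ on $ss(\varphi_tF)$.

Put $G_t=T_{-2be^{-t}}\varphi_tF$. With respect to the parameter $1-e^{-t}\in[0,1)$, this path has Hamiltonian between $0$ and $4b\rho$ on its microsupport. By Lemma 2.1(2), every continuation map $G_0\to G_n$ has $8b$-torsion cone.

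Let $G_\infty=\operatorname{colim}_nG_n$. By Lemma 2.1(1), the cone of $G_0\to G_\infty$ is torsion. Hence $F\simeq G_0\simeq G_\infty$ in $\mathcal Q$. By (S1) and (4.3),
$$ss(G_\infty)\subset\bigcap_N\overline{\bigcup_{n\ge N}ss(G_n)}\subset\Gamma_g\cup\Omega^c.$$
So $G_\infty\in\mathcal A_g$.

**Step 4.** We now have an equivalence $\mathcal A_f\simeq\mathcal A_0$ over $\mathcal Q$. It fixes the common subcategory $\mathrm{Sh}_{\Omega^c}$, so it descends to the quotients (4.1).

By Lemma 2.2, $\tau_a$ is invertible away from $\operatorname{supp}\rho$. So torsion objects have microsupport in $\operatorname{supp}\rho$, and microlocalization along $\partial X\times0$ factors through $\mathcal Q$. The equivalence therefore commutes with restriction to $\partial X$. ∎

## 5. Thickening and descent

A general domain need not be embeddable. We thicken it by a bundle with closed fibres, so that compactly supported deformations remain compactly supported.

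**Lemma 5.1.** *Let $X'$ be a Liouville domain with a stable polarization and a twist $\gamma:X'\to B\mathrm{Pic}(\mathcal C)$. For some $k$, the domain $X'\times D^*\mathbb T^k$ is embeddable, where $\mathbb T^k$ is the torus and $D^*\mathbb T^k$ has the fibre polarization.*

*Proof.* The polarization is an isomorphism $TX'\oplus\mathbb C^a\cong E\otimes\mathbb C$ for a real bundle $E$. Choose a real bundle $E'$ with $TX'\oplus E'\cong E\oplus\mathbb R^b$ and $b$ large. Let $N$ be the double of the disc bundle of $E'$, taken over a slightly larger domain.

Then $N$ is closed and retracts onto $X'\subset N$. Moreover $TX'\oplus\mathbb C^k\cong TN|_{X'}\otimes\mathbb C$ for $k=a+b$. This is a formal contact embedding of a neighbourhood of $X'\times0$ in $J^1N$, with trivialized normal bundle.

As in [Sh], Gromov's h-principle [EM, 12.3.1] deforms it to a contact embedding. The neighbourhood theorem [Ge, 2.5.15] then gives an open contact embedding in $J^1N$ of a neighbourhood of $X'\times0\times0\subset\widehat{X'}\times\mathbb C^k\times\mathbb R$. Up to stable homotopy, the fibre polarization pulls back to the given polarization times $\mathbb R^k$.

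Take a product of $k$ small exact figure-eight curves in $\mathbb C$, with generic lobe areas. It lifts to an embedded Legendrian $\mathbb T^k\subset\mathbb C^k\times\mathbb R$ near the origin, with null-homotopic Gauss map. A neighbourhood of it is strictly contactomorphic to a neighbourhood of the zero section in $J^1\mathbb T^k$ [Ge, 6.2.2]. We obtain an open contact embedding in $J^1N$ of a neighbourhood of $X'\times\mathbb T^k\times0$, respecting stable polarizations up to homotopy.

A relatively compact part of $J^1N$ embeds in $S^*(N\times S^1)$. The twist extends to $N\times S^1$ through the retraction. Finally, $\ell_{-t}$ moves any given compact set into the embedded neighbourhood for large $t$. Since $\ell_{-t}$ is isotopic to the identity, (M1) finishes the proof. ∎

For a fibre bundle $\pi$ and a sheaf of categories $\mathcal S$ on its base, write $\mathcal S'=\pi_*\pi^*\mathcal S$. Write $\mathfrak S'$ for the categories of §1 formed with $\mathcal S'_\lambda$ in place of $\mathcal S_\lambda$.

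**Proposition 5.2.** *Let $(Y,\lambda)$ be any Liouville domain with a Maslov datum. There is a bundle $\pi:P\to Y$ with closed connected fibres such that:*

1. *Theorem A(1) holds for $\mathfrak S'$.*
2. *For every $g\in C_c^\infty(\operatorname{int}Y)$ there is an equivalence $\mathfrak S'(Y,\lambda+dg)\simeq\mathfrak S'(Y,\lambda)$ commuting with restriction to $\partial Y$.*

*Proof.* Let $\dim Y=2n$. Let $P$ be the bundle with fibre $Q=U(n)/O(n)\times\mathbb T^k$ associated to the unitary frame bundle. For a stable polarization one may simply take $P=Y\times\mathbb T^k$.

A unitary connection $A$ gives the usual coupling form on the fibrewise cotangent bundle. In a local trivialization it is
$$\lambda_X=\lambda+\lambda_{T^*Q}+\langle\mu,A\rangle,$$
where $\mu$ is the moment map of $T^*Q$. The form $d\lambda_X$ is symplectic near the zero section $P$.

Let $\kappa$ be the squared fibre norm for an invariant metric on $Q$. Since $\kappa$ Poisson commutes with $\mu$, its Hamiltonian field $v_\kappa$ is the fibrewise one. Hence the Liouville field satisfies
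$$Z_X\kappa=\lambda_X(v_\kappa)=2\kappa.\tag{5.1}$$
Along $P$, the field $Z_X$ projects to the Liouville field of $Y$. So $X=\{\kappa\le\delta\}$ is a Liouville domain for small $\delta$.

Give $X$ the polarization and twist of (M3). Embeddability depends only on the completion, so Lemma 5.1 makes $X$ embeddable for a suitable $k$. By (M2) and (M3), the microsheaves supported on $P\times\mathbb R$ form the pullback of $\mu sh_{Y\times\mathbb R}$. Thus
$$\mathfrak S'_\Lambda(Y,\lambda)=\mathfrak S_{\pi^{-1}\Lambda}(X,\lambda_X).$$
By (5.1), an object is supported in $\{\kappa=0\}$ exactly when this holds along the boundary. This condition is preserved and reflected by restriction to a subdomain containing the skeleton. Now (1) follows from Proposition 4.1.

For (2), put $\tilde g=g\cdot\beta(\kappa)$, where $\beta=1$ near $0$ and $\beta=0$ near $\delta$. Since $d\tilde g(v_\kappa)=0$, equation (5.1) also holds for $\lambda_X+d\tilde g$. Hence $\mathfrak S'(Y,\lambda+dg)$ is the subcategory of $\mathfrak S(X,\lambda_X+d\tilde g)$ cut out by the same boundary condition. Apply Proposition 4.2. ∎

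**Lemma 5.3.** *Let $\mathcal S$ be a sheaf of stable categories on a compact space $Y$. Let $\pi:P\to Y$ be a bundle whose fibre $Q$ is a closed connected manifold.*

1. *For compact $K\subset Y$, the pullback $u:\mathcal S(K)\to\mathcal S'(K)$ is monadic. It has both adjoints, and they commute with restriction.*
2. *If $K'\subset K$ is compact and $\mathcal S'(K)\to\mathcal S'(K')$ is an equivalence, then so is $\mathcal S(K)\to\mathcal S(K')$.*

*Proof.* If $P$ is trivial over $K$, then by (H), $u$ is the constant-diagram functor $\mathcal S(K)\to\operatorname{Fun}(Q,\mathcal S(K))$. Since $Q$ is a finite complex, the limit and colimit over $Q$ exist and commute with exact functors. These are the two adjoints. Evaluation at a point is a retraction of $u$. So $u$ is conservative, and every $u$-split simplicial object is split.

In general, $u$ is a finite limit of such functors, indexed by a trivializing compact cover and its intersections. The adjoints glue [HA, 4.7.4.18], and $u$ is conservative. A $u$-split simplicial object is locally split, so its local colimits glue to a colimit, which $u$ preserves. The Barr–Beck theorem [HA, 4.7.3.5] gives (1).

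In (2), both categories are monadic over $\mathcal S'(K')$, and restriction commutes with the left adjoints. So restriction is an equivalence by [HA, 4.7.3.16]. ∎

## 6. Proof of Theorem A

### Part (1)

Apply Proposition 5.2 with $Y=W$. By Lemma 5.3, $\mathfrak S(W,\lambda)$ is the category of modules over a colimit-preserving monad on the presentable category $\mathfrak S'(W,\lambda)$. It is therefore presentable.

The functor $u$ is conservative and preserves limits and colimits, and $\mathfrak S_\Lambda=u^{-1}\mathfrak S'_\Lambda$. So $\mathfrak S_\Lambda$ is presentable and closed under limits and colimits. It is dualizable by (D). The restriction statement follows from Lemma 5.3(2).

### Part (2)

We express invariance in terms of restriction functors, so that Lemma 5.3(2) applies.

Choose a smooth $2$-periodic function $\theta:\mathbb R\to[0,1]$ that equals $0$ within distance $1/3$ of the even integers and $1$ within distance $1/3$ of the odd integers. Choose $W_1=Z^{-\epsilon}W$ containing $\operatorname{supp}f$ in its interior, and $C>2\max|\theta'(s)f(w)|$. Put
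$$A=W_1\times\{s:\operatorname{dist}(s,\mathbb Z)\ge1/3\}.$$
In the contact manifold $V=(\widehat W\times T^*\mathbb R\times\mathbb R,\ dz+\lambda+\sigma\,ds)$, consider the closed set
$$\Sigma=\{z=\theta(s)f(w),\ \ |\sigma|\le C,\ \ \sigma=0\text{ unless }(w,s)\in A\}.$$

For integers $i\le j$, let $\mathcal B[i,j]$ be the sections of $\mu sh_\Sigma$ over $\Sigma\cap\{w\in W,\ i\le s\le j\}$. By (M2) and (K),
$$\mathcal B[i,i]=\mathfrak S(W,\lambda+\theta(i)df),\qquad\mathcal B[i,l]=\mathcal B[i,j]\times_{\mathcal B[j,j]}\mathcal B[j,l].\tag{6.1}$$

**Claim.** *The restrictions from $\mathcal B[i,i+2]$ to $\mathcal B[i,i]$ and to $\mathcal B[i+2,i+2]$ are equivalences.*

By periodicity, and by exchanging the roles of $\lambda$ and $\lambda+df$, we may take $i=0$. Choose a function $v(s)$ with $v=0$ on $[1/4,7/4]$, $0\le v'\le1/2$ and $v(0)<0<v(2)$. Then
$$Y=W\times[0,2]_s\times[-3C,3C]_\sigma,\qquad\lambda_Y=\lambda+\sigma\,ds-d(\sigma v)$$
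is a Liouville domain. Put $\mathfrak e=\partial Y\cap\{\sigma=0\}$.

Let $g=\theta(s)f(w)\beta(\sigma)$, where $0\le\beta\le1$, $\beta=1$ on $[-2C,2C]$, and $\operatorname{supp}\beta\subset(-3C,3C)$. Then $g\in C_c^\infty(\operatorname{int}Y)$. The form $\lambda_Y+dg$ is the one induced on the hypersurface $\{z=g-\sigma v\}\subset V$. Over $Y$, this hypersurface contains $\Sigma$. The Liouville field of $\lambda_Y+dg$ satisfies
$$\dot\sigma=(1-v')\sigma+\partial_sg,\qquad\dot s=v-\partial_\sigma g,\qquad\dot w=Z\ \text{ for }w\notin W_1.$$

Consider a trajectory starting outside $\Sigma$. Where $|\sigma|\ge C$, the quantity $|\sigma|$ increases at a rate bounded below. Where $0<|\sigma|\le C$ and $(w,s)\notin A$, we have $\partial_sg=\partial_\sigma g=0$. There $|\sigma|$ grows exponentially and $(w,s)$ stays outside $A$. So the trajectory reaches $\partial Y$ at a point with $\sigma\neq0$.

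Conversely, $\Sigma$ meets $\partial Y$ within $\mathfrak e$. Since supports are unions of trajectories,
$$\mathcal B[0,2]=\mathfrak S(Y,\lambda_Y+dg;\mathfrak e).$$

For $\lambda_Y$ itself we have $\dot\sigma=(1-v')\sigma$, so the stop $\mathfrak e$ forces supports to lie in $\{\sigma=0\}=W\times[0,2]$. By (M2), the resulting sheaf of categories is pulled back from $W$. The bundle $P$ of Proposition 5.2, restricted to $W\times[0,2]$, is also a pullback from $W$. By (H), the restriction of $\mathfrak S'(Y,\lambda_Y;\mathfrak e)$ to either end $W\times\{0\}$ or $W\times\{2\}$ is an equivalence.

Both ends lie in $\partial Y$. By Proposition 5.2(2), the same holds for $\mathfrak S'(Y,\lambda_Y+dg;\mathfrak e)$. Lemma 5.3(2), applied to the sheaf of objects supported in $\Sigma$, proves the claim.

Now consider the restrictions
$$\mathcal B[0,3]\to\mathcal B[0,2]\to\mathcal B[0,1]\to\mathcal B[0,0].$$
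By the claim and (6.1), both two-step composites are equivalences. Hence so is the last arrow. The chain $\mathcal B[-2,1]\to\mathcal B[-1,1]\to\mathcal B[0,1]\to\mathcal B[1,1]$ treats the other end. Define $\Phi$ by
$$\mathfrak S(W,\lambda+df)=\mathcal B[1,1]\xleftarrow{\ \sim\ }\mathcal B[0,1]\xrightarrow{\ \sim\ }\mathcal B[0,0]=\mathfrak S(W,\lambda).$$

Near $\partial W$, the set $\Sigma$ is $\{z=\sigma=0\}$. By (M2) and (H), $\Phi$ commutes with restriction to $\partial W$, so it preserves every stop condition. If the support of $F$ misses $\operatorname{supp}f$, then the pullback of $F$ to $V$ is an object of $\mathcal B[0,1]$ that restricts to $F$ at both ends. So $\Phi F\simeq F$.

Finally, a Liouville homotopy gives a diffeomorphism of completions that pulls $\lambda_1$ back to $\lambda_0+df$ with $f$ compactly supported. At infinity it is induced by the Gray isotopy [CE, Prop. 11.8]. Use part (1) to pass to a domain containing $\operatorname{supp}f$ in its interior, and apply $\Phi$.

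### Part (3)

Choose $f\in C_c^\infty(\operatorname{int}W)$ with $\lambda+df=\lambda'$ on $W'$. Let $\mathfrak c'$ be the skeleton of $W'$. Extension by zero and part (2) give
$$\mathfrak S(W',\lambda';\emptyset)=\mathfrak S_{\mathfrak c'}(W,\lambda+df)\subset\mathfrak S(W,\lambda+df;\emptyset)\simeq\mathfrak S(W,\lambda;\emptyset).$$
By part (1), this is an inclusion of presentable categories that preserves limits and colimits. So it has both adjoints.

### Part (4)

A symplectomorphism of completions is isotopic to an exact one [CE, Lemma 11.2]. So suppose $\lambda$ and $\lambda'=\lambda+dh$ are two finite-type Liouville structures on one manifold, with no condition on $h$ at infinity.

Choose domains $W_0\Subset W_1\Subset W_2$, where $W_0$ and $W_2$ are defining domains for $\lambda$, and $W_1$ is a defining domain for $\lambda'$. Let $\chi$ equal $1$ near $\partial W_1$ and have support in $\operatorname{int}W_2\setminus W_0$. Put $\lambda''=\lambda+d(\chi h)$. We obtain fully faithful functors
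$$\mathfrak S(W_0,\lambda;\emptyset)\subset\mathfrak S(W_1,\lambda'';\emptyset)\subset\mathfrak S(W_2,\lambda'';\emptyset)\xrightarrow{\ \Phi\ }\mathfrak S(W_2,\lambda;\emptyset)=\mathfrak S(W_0,\lambda;\emptyset).$$
By part (2), the composite fixes every object up to isomorphism. Hence both inclusions are equivalences.

On $W_1$ we have $\lambda''=\lambda'+d((\chi-1)h)$, and $(\chi-1)h$ vanishes near $\partial W_1$. A second application of part (2) gives
$$\mathfrak S(W_0,\lambda;\emptyset)\simeq\mathfrak S(W_1,\lambda'';\emptyset)\simeq\mathfrak S(W_1,\lambda';\emptyset).\qquad∎$$
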